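\documentclass[reqno]{amsart}
\usepackage{amssymb,mathtools,booktabs}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\im}{Im}
\def \R {\mathbb{R}}
\def \p {\partial}
\def \ep {\epsilon}
\def \om {\omega}
\def \D {\mathcal{D}}
\def \E {\mathcal{E}}
\def \Hi {\mathcal{H}}
\def \one {\mathbf{1}}
\numberwithin{equation}{section}

\begin{document}

\title[The sharp threshold for inviscid damping]{The sharp threshold for inviscid damping of 2D Euler flows at Yudovich regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1971 Moore and Saffman computed the least vorticity that a uniform elliptical vortex needs in order to remain steady in a shear or a strain. We prove that their value is the exact threshold for nonlinear inviscid damping of arbitrary vortices of one sign.

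For every linear flow in the plane, the velocity of all perturbations with $0\le\om\le M$ and finite second moment tends to zero uniformly if and only if there is no steady elliptical patch of height at most $M$. For the Couette flow the threshold is $3+2\sqrt2$, and below it the rescaled vorticity converges to the semicircle law. For hyperbolic flows the decay is exponential for compactly supported data, damping holds in a full $L^\infty$ ball without a sign condition, and solutions at the threshold resolve into Moore--Saffman ellipses. No derivative of the vorticity is assumed. The proofs rest on a new sharp inequality for the Biot--Savart law, with equality on ellipses.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A steady flow of an ideal fluid can stretch a vorticity perturbation until the velocity it induces disappears. This is inviscid damping. Its nonlinear theory began with Bedrossian and Masmoudi~\cite{BM} and was extended to monotone shear flows in~\cite{IJ,MZ}. These theorems treat periodic perturbations that are small in a Gevrey class, and there are obstructions at lower regularity~\cite{LZ,DM}.

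Guo and Luo~\cite{GL1} asked whether a steady Euler flow can be asymptotically stable in the class of bounded vorticities, where Yudovich~\cite{Y} proved well-posedness. They showed that small perturbations of certain non-negative shear flows leave every compact subset of an infinite channel. Their proof uses the exponential decay of the Green function, and they pointed to the whole plane as an open case. In~\cite{GL2} they then proved decay of the velocity near the Couette flow, in the channel and in the plane, for non-negative vorticity that is sufficiently small in $L^\infty$.

Some restriction on the size is needed, because a strong vortex holds itself together. Moore and Saffman~\cite{MS} found that a uniform elliptical patch can be steady in a pure strain only if the strain rate is at most about $0.15$ times its vorticity. In an opposing shear the corresponding ratio is $3-2\sqrt2$. Kida~\cite{Kida} showed that weaker ellipses are stretched without bound. These computations have long served as a criterion for the tearing of vortices~\cite{MS2,Saffman}, although they concern one explicit family of solutions. This leads to the following question.
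\begin{center}
\textit{How strong must a vortex of arbitrary shape be to escape inviscid damping?}
\end{center}
We answer it for vortices of one sign in every linear flow on $\R^2$: no such vortex does better than the ellipse.

Let $A$ be a real traceless $2\times2$ matrix and write $z=(x,y)$. The field $Az$ is a steady Euler flow with constant vorticity, and a vorticity perturbation $\om$ solves
\begin{equation}\label{eq:euler}
\begin{cases}
\p_t\om+(Az+u)\cdot\nabla\om=0,\qquad u=(u^x,u^y)=\nabla^\perp\Delta^{-1}\om,\\
\om|_{t=0}=\om_{in}\in L^1\cap L^\infty(\R^2),
\end{cases}
\end{equation}
where $\nabla^\perp=(-\p_y,\p_x)$. A rotation of the axes makes the diagonal of $A$ vanish. After a further rotation by $\pi/2$ if necessary, we have
\begin{equation}\label{eq:normal}
Az=(\alpha y,\beta x),\qquad \alpha+\beta\ge0 .
\end{equation}
We use this form throughout. The Couette flow is $(\alpha,\beta)=(1,0)$. The flow is hyperbolic when $\alpha,\beta>0$, and $(\alpha,\beta)=(1,1)$ is the pure strain of unit rate.

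\subsection{Main result}
Define
\begin{equation}\label{eq:Mstar}
M_*:=\min_{r>1}\Big(\alpha r+\frac\beta r\Big)\frac{r+1}{r-1}\quad\text{if $\alpha>0$ and $\beta\ge0$},\qquad M_*:=0\quad\text{otherwise}.
\end{equation}
When $M_*>0$, it is the height of a steady elliptical patch whose aspect ratio is the minimizer $r_*$; see Lemma~\ref{lem:ellipse}.

\begin{theorem}\label{thm:main}
Let $A$ be as in \eqref{eq:normal} and let $M>0$. The following are equivalent.
\begin{enumerate}[(i)]
\item For every $\om_{in}$ with
\begin{equation}\label{eq:data}
0\le\om_{in}\le M,\qquad \int(1+|z|^2)\,\om_{in}\,dz<\infty,
\end{equation}
the Yudovich solution of \eqref{eq:euler} satisfies $\|u(t)\|_{L^\infty(\R^2)}\to0$ as $t\to\infty$.
\item $M<M_*$.
\end{enumerate}
In particular, the threshold is $3+2\sqrt2\approx5.83$ for the Couette flow and $\sqrt{22+10\sqrt5}\approx6.66$ for the pure strain of unit rate.
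\end{theorem}

\begin{remark}[Large data]
Near the Couette flow the perturbation may be almost six times the background vorticity. Its mass, shape and roughness are unrestricted, and the initial flow may contain large regions of closed streamlines.
\end{remark}

\begin{remark}[The sign condition]
The reflection $(x,y)\mapsto(y,x)$ gives the same theorem for non-positive data, with $\alpha$ and $\beta$ exchanged. For the Couette flow that threshold is zero, in agreement with the non-damping theorem of~\cite{GL2}.
\end{remark}

\begin{remark}[Loss of compactness]
Decay of $u$ implies $\om(t,\cdot+z(t))\rightharpoonup0$ in $L^p$, $1<p<\infty$, along every path $z(t)$. Since the $L^p$ norms are conserved, no non-zero orbit below the threshold is relatively compact, even modulo translations.
\end{remark}

\subsection{A universal profile near the Couette flow}
Below the threshold we also obtain a rate and the limiting distribution of the vorticity. That distribution depends on the data only through their mass.

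\begin{theorem}\label{thm:couette}
Let $Az=(y,0)$. Let $\om_{in}$ satisfy \eqref{eq:data} with $M<3+2\sqrt2$ and have mass $m>0$. Then, as $t\to\infty$,
\begin{equation}\label{eq:couette-rate}
\|u(t)\|_{L^\infty}\lesssim\Big(\frac{\log\log t}{\log t}\Big)^{1/4},\qquad
\int y^2\om(t)\,dz=\frac{m^2}{2\pi}\log t+O(\log\log t).
\end{equation}
Moreover, with $\sigma_t=(\frac m{2\pi}\log t)^{1/2}$, every bounded continuous $\varphi$ satisfies
\begin{equation}\label{eq:semicircle}
\lim_{t\to\infty}\int\varphi\Big(\frac x{t\sigma_t},\frac y{\sigma_t}\Big)\om(t,z)\,dz=\frac m{2\pi}\int_{-2}^2\varphi(s,s)\sqrt{4-s^2}\,ds .
\end{equation}
\end{theorem}

\subsection{Exponential decay for hyperbolic flows}
For $\alpha,\beta>0$ put
\[
\lambda:=\sqrt{\alpha\beta},\qquad M_0:=\Big(\frac{2\pi\lambda^3}{\alpha+\beta}\Big)^{1/2}.
\]
The eigenvalues of $A$ are $\pm\lambda$. For the pure strain of unit rate, $M_0=\sqrt\pi$.

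\begin{theorem}\label{thm:hyp}
Let $\alpha,\beta>0$, and let $\om_{in}\in L^1\cap L^\infty$ satisfy
\begin{equation}\tag{H}\label{eq:H}
0\le\om_{in}\le M<M_*\qquad\text{or}\qquad |\om_{in}|\le M<M_0 .
\end{equation}
Then $\|u(t)\|_{L^\infty}\to0$. If $\om_{in}$ is supported in a disc of diameter $d$, then
\begin{equation}\label{eq:exp}
\|u(t)\|_{L^\infty}\le Cd\,e^{-ct}\qquad\text{for all $t\ge0$},
\end{equation}
where $c,C>0$ depend only on $A$ and $M$.
\end{theorem}

\begin{remark}[Asymptotic stability in the Yudovich class]
The second case of \eqref{eq:H} contains a neighborhood of zero in $L^1\cap L^\infty$. Hyperbolic flows therefore answer the question of~\cite{GL1} in a strong form: every small Yudovich perturbation, of any sign, has a velocity that decays uniformly in space. We know of no earlier example of a steady Euler flow with this property.
\end{remark}

\subsection{Dynamics at the threshold}
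By a \emph{critical ellipse} we mean a set $\{r_*x^2+y^2/r_*\le c\}$ with $c>0$. In a hyperbolic flow, these are the only structures that survive at height $M_*$.

\begin{theorem}\label{thm:threshold}
Let $\alpha,\beta>0$, and let $\om_{in}$ be compactly supported with $0\le\om_{in}\le M_*$. There are at most countably many critical ellipses $\E_j$, possibly none, and distinct points $z_j$ with $Az_j=\lambda z_j$, such that
\[
\lim_{t\to\infty}\big\|u(t)-\nabla^\perp\Delta^{-1}\big(M_*\one_{\E(t)}\big)\big\|_{L^\infty}=0,\qquad \E(t):=\bigcup_j\big(e^{\lambda t}z_j+\E_j\big).
\]
\end{theorem}

\subsection{Comparison of stability results}
Table~\ref{tab} lists the closest nonlinear results.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{@{}llll@{}}
\toprule
\textbf{Setting}&\textbf{Perturbation}&\textbf{Decay}&\textbf{Reference}\\
\midrule
Periodic monotone shear&small, Gevrey&to a nearby shear&\cite{BM,IJ,MZ}\\
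Shear in a channel&small in $L^\infty$&on compact sets&\cite{GL1}\\
Couette, channel or $\R^2$&$0\le\om\le\ep$&uniform&\cite{GL2}\\
\midrule
Linear flows in $\R^2$&$0\le\om\le M<M_*$ (sharp)&uniform&Theorem \ref{thm:main}\\
Hyperbolic flows in $\R^2$&$|\om|\le M<M_0$&uniform&Theorem \ref{thm:hyp}\\
\bottomrule
\end{tabular}
\caption{Nonlinear asymptotic stability for the 2D Euler equations.}\label{tab}
\end{table}

\subsubsection{Damping without derivatives}
The work nearest to ours is~\cite{GL2}. For the Couette flow in $\R^2$ it proves statement (i) of Theorem~\ref{thm:main} when $M$ is sufficiently small, together with the lower bound $\int y^2\om\gtrsim\log t$. We borrow from it the time-weighted Hamiltonian \eqref{eq:F}, with a small modification, and the way this functional detects concentration. In~\cite{GL2} smallness is used to absorb the nonlinear term in its derivative. At large amplitude that term cannot be absorbed, and we prove instead that it is integrable in time.

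\subsubsection{Vortices in a strain}
The steady ellipses and the values of $M_*$ are due to Moore and Saffman~\cite{MS} and Kida~\cite{Kida}. Their stability and the erosion of non-uniform vortices have been studied by linear, asymptotic and numerical methods; see~\cite{Dr,LDC}. The implication (i)$\Rightarrow$(ii) follows from these classical solutions. The converse is what we prove here.

\subsubsection{Threshold theorems and ellipse laws}
Theorem~\ref{thm:main} is a fluid counterpart of scattering below the ground state for focusing dispersive equations~\cite{KM}. Our two-particle functional follows the interaction Morawetz method~\cite{CKSTT}, and the idea of applying a sharp inequality in sliding windows comes from Dodson and Murphy~\cite{DoMu}. The kernel $x^2/|z|^2$ in our inequality also appears, added to a logarithm, in the ellipse law of~\cite{CMMRSV}. That result uses convexity of the energy, which is lost without the logarithm.

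\subsection{Methodology and outline}
The background flow increases the moment $\int xy\,\om$, while the rotation of the vortex may decrease it. We show that the background always wins when $M<M_*$. This does not yet give damping, since a vortex could shed a filament and keep its core. To exclude that, we apply the inequality to suitably chosen parts of the vorticity, which all obey the same bound $0\le\om\le M$.

\begin{itemize}
\item Section~\ref{sec:prelim} records the virial identity and the steady ellipses.
\item Section~\ref{sec:ineq} proves the sharp inequality. A harmonic function of the slope reduces it to a one-dimensional estimate for the Hilbert transform.
\item Section~\ref{sec:couette} proves Theorem~\ref{thm:couette} through an interaction Morawetz estimate.
\item Section~\ref{sec:hyp} proves Theorems~\ref{thm:hyp}, \ref{thm:main} and \ref{thm:threshold}. The main step is that the thickness of the vortex halves in a fixed time.
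\item Section~\ref{sec:discuss} lists the questions that remain.
\end{itemize}

\section{Yudovich solutions in a linear flow}\label{sec:prelim}

\subsection{The Biot--Savart law and the flow}
We write
\[
u[\om](z)=\frac1{2\pi}\int\frac{(z-z')^\perp}{|z-z'|^2}\,\om(z')\,dz',\qquad (x,y)^\perp=(-y,x).
\]
The \emph{mass} of a set is the integral of $|\om|$ over it. If $|\om|\le M$, rearrangement gives $\|u[\om]\|_{L^\infty}\le(M\|\om\|_{L^1}/\pi)^{1/2}$. Splitting the integral at distance $\rho$, we get
\begin{equation}\label{eq:local-u}
|u[\om](z)|\le\Big(\frac M\pi\int_{B(z,\rho)}|\om|\Big)^{1/2}+\frac{\|\om\|_{L^1}}{2\pi\rho}.
\end{equation}

We use Yudovich's theorem~\cite{Y} in the following form. For $\om_{in}\in L^1\cap L^\infty$, equation \eqref{eq:euler} has a unique global solution $\om\in C([0,\infty);L^1)\cap L^\infty$. It is given by $\om(t)=\om_{in}\circ\Phi_t^{-1}$, where $\Phi_t$ is the area-preserving flow of $Az+u$, and $u$ is bounded and log-Lipschitz. The globally Lipschitz term $Az$ does not affect the Lagrangian proof in~\cite[Chapter 2]{MP}. Finite second moments are propagated. For a set of particles $F$ we write $F(t)=\Phi_t(F)$. The equation is invariant under $\om\mapsto\om(t,\ell z)$ for $\ell>0$ and under $\om\mapsto\om(t,z+e^{tA}z_0)$.

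\subsection{The virial identity}
In double integrals we write $\delta f=f(z)-f(z')$ and $\om\om'=\om(z)\om(z')\,dz\,dz'$. For $\om\ge0$ with mass $m>0$, finite second moment and center of mass $\bar z=(\bar x,\bar y)$, set
\begin{gather*}
X=\int(x-\bar x)^2\om,\qquad Y=\int(y-\bar y)^2\om,\qquad Z=\int(x-\bar x)(y-\bar y)\om,\\
P_x=\frac1{4\pi}\iint\frac{(\delta x)^2}{|\delta z|^2}\om\om',\qquad P_y=\frac1{4\pi}\iint\frac{(\delta y)^2}{|\delta z|^2}\om\om'.
\end{gather*}
Both $P_x$ and $P_y$ are positive, and $P_x+P_y=m^2/4\pi$. Symmetrization in $z,z'$ shows that $u=u[\om]$ satisfies
\begin{equation}\label{eq:sym}
\int u\,\om=0,\qquad \int z\cdot u\,\om=0,\qquad \int xu^y\om=P_x,\qquad \int yu^x\om=-P_y .
\end{equation}
We define
\begin{equation}\label{eq:D}
\D:=\alpha Y+\beta X+P_x-P_y .
\end{equation}

\begin{lemma}\label{lem:virial}
Let $\om\ge0$ solve \eqref{eq:euler}. Suppose $\om_F=\om\one_{F(t)}$ has mass $m>0$ and finite second moment, and let $w=u-u[\om_F]$. The quantities associated with $\om_F$ satisfy
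\[
\frac{d\bar z}{dt}=A\bar z+\frac1m\int w\,\om_F,\qquad
\frac{dZ}{dt}=\D+\int\big((y-\bar y)w^x+(x-\bar x)w^y\big)\om_F .
\]
\end{lemma}
\begin{proof}
Differentiate along the trajectories of $Az+u[\om_F]+w$ and apply \eqref{eq:sym} to $\om_F$.
\end{proof}

\subsection{Steady ellipses}
We recall the computation of~\cite{MS,Kida}.

\begin{lemma}\label{lem:ellipse}
If $M>0$ and $M\ge M_*$, then \eqref{eq:euler} has a steady solution $M'\one_\E$ with $\E$ an ellipse and $0<M'\le M$.
\end{lemma}
\begin{proof}
Inside $\E=\{rx^2+y^2/r\le c\}$, Kirchhoff's formula gives
\begin{equation}\label{eq:kirchhoff}
u[M'\one_\E]=\frac{M'}{1+r}\,(-y,rx).
\end{equation}
The total velocity is tangent to $\p\E$, and the patch is steady, exactly when
\[
(\alpha r+\beta/r)(r+1)=M'(r-1).
\]
If $\alpha>0$ and $\beta\ge0$, take $r=r_*$ and $M'=M_*$. In the other cases there are solutions with arbitrarily small $M'>0$. If $\alpha+\beta=0$, take $r=1$. If $\alpha=0<\beta$, take $r$ large. If $\alpha\beta<0$ and $\alpha+\beta\ne0$, take $r$ close to $\sqrt{-\beta/\alpha}\ne1$, on the appropriate side.
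\end{proof}

With $r=e^s$, the logarithm of the function in \eqref{eq:Mstar} is $\log(\alpha e^s+\beta e^{-s})+\log\coth(s/2)$. It is strictly convex on $(0,\infty)$ and tends to infinity at both ends, so $r_*$ exists and is unique. For the Couette flow $r_*=1+\sqrt2$. For the pure strain the function equals $2(1+k^2)/(k-k^3)$ with $k=\frac{r-1}{r+1}$, and it is least at $k^2=\sqrt5-2$. This gives the two values in Theorem~\ref{thm:main}.

\section{A sharp inequality for the Biot--Savart law}\label{sec:ineq}

The ratio $P_y/P_x$ can be read as the aspect ratio of a vortex. The next theorem says that a vortex is at least as spread out as the uniform ellipse with the same height, mass and aspect ratio.

\begin{theorem}\label{thm:ineq}
Let $0\le\om\le M$ have mass $m\in(0,\infty)$ and finite second moment, and let $r=P_y/P_x$. Then
\begin{equation}\label{eq:ineq}
Y\ge\frac{m^2}{4\pi M}\,r,\qquad X\ge\frac{m^2}{4\pi M}\,\frac1r .
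\end{equation}
Both are equalities when $\om=M\one_\E$ and $\E$ is an ellipse with horizontal and vertical axes.
\end{theorem}

The statement about ellipses follows from \eqref{eq:sym} and \eqref{eq:kirchhoff}. By symmetry it suffices to prove the first inequality. Dividing by $M$, we may assume $M=1$. Truncation and mollification preserve the bounds $0\le\om\le1$ and approximate $m,Y,P_x,P_y$. So we may also assume $\om\in C_c^\infty$ and, after a translation, $\bar y=0$.

For $\im\tau>0$ define the holomorphic function
\[
G(\tau):=\frac1{m^2}\iint\frac{\delta y}{\delta x+\tau\,\delta y}\,\om\om' .
\]
It is the Cauchy transform of the distribution of $-\delta x/\delta y$ over pairs of particles. The Biot--Savart law corresponds to $\tau=i$. On the real axis the interaction becomes one-dimensional, and we estimate it there first.

\subsection{The estimate on the real axis}

\begin{lemma}\label{lem:boundary}
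For every $s\in\R$, the limit $G(s+i0)=\lim_{\ep\downarrow0}G(s+i\ep)$ exists, is non-zero, and satisfies
\[
\im\frac1{G(s+i0)}\ge\frac{m^2}{4\pi Y}.
\]
\end{lemma}
\begin{proof}
Replacing $\om$ by $\om(x-sy,y)$ preserves $m$, $Y$ and the bounds on $\om$, and replaces $G(\tau)$ by $G(\tau+s)$. We may therefore take $s=0$. Let $\Hi f(x)=\frac1\pi\,\mathrm{p.v.}\int\frac{f(x')}{x-x'}dx'$ and set
\begin{gather*}
\varrho(x)=\int\om(x,y)\,dy,\qquad N(x,y)=\int\sign(y-y')\,\om(x,y')\,dy',\\
\Lambda=\iiint|y-y'|\,\om(x,y)\om(x,y')\,dy\,dy'\,dx=2\int yN\om\,dz>0 .
\end{gather*}
For fixed $y\ne y'$, convolution in $x$ with $(x+i\ep\,\delta y)^{-1}$ has norm at most $2\pi$ on $L^2(\R)$. As $\ep\downarrow0$ it converges strongly to $\pi(\Hi-i\sign\delta y)$. Dominated convergence and the antisymmetry of $\Hi$ give
\begin{equation}\label{eq:G0}
m^2G(i0)=2\pi\big(\langle y,\Hi\varrho\rangle-i\langle y,N\rangle\big),\qquad -m^2\im G(i0)=\pi\Lambda,
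\end{equation}
where $\langle\cdot,\cdot\rangle$ is the inner product of $L^2(\om\,dz)$.

We claim that $\Hi\varrho$ and $N$ are orthogonal in this space and have the same norm. On each vertical line, $N$ increases from $-\varrho$ to $\varrho$ and $dN=2\om\,dy$. Hence
\[
\int N\om\,dy=0,\qquad \int N^2\om\,dy=\frac{\varrho^3}3 .
\]
The first identity gives the orthogonality, because $\Hi\varrho$ depends only on $x$. Next, $\varrho+i\Hi\varrho$ extends holomorphically to the upper half-plane and decays like the inverse of the distance to the origin. Thus $\int(\varrho+i\Hi\varrho)^3dx=0$, whose real part reads $\int\varrho(\Hi\varrho)^2=\frac13\int\varrho^3$. This proves the claim, and Bessel's inequality yields
\begin{equation}\label{eq:bessel}
m^4|G(i0)|^2\le4\pi^2\,Y\cdot\frac13\int\varrho^3dx .
\end{equation}

We now use $\om\le1$. It gives $|y-y'|\ge\frac12|N(x,y)-N(x,y')|$, so
\[
\Lambda\ge\frac18\int\Big(\iint_{[-\varrho,\varrho]^2}|n-n'|\,dn\,dn'\Big)dx=\frac13\int\varrho^3dx .
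\]
Together with \eqref{eq:G0} and \eqref{eq:bessel}, this gives $m^2|G(i0)|^2\le-4\pi Y\im G(i0)$. The lemma follows because $\im(1/G)=-\im G/|G|^2$.
\end{proof}

The cubic identity for the Hilbert transform is classical. It plays a similar role in Voiculescu's free Cram\'er--Rao inequality~\cite{V}.

\subsection{Conclusion of the proof of Theorem \ref{thm:ineq}}
By the Cauchy--Schwarz inequality,
\[
-\im G(\tau)=\frac{\im\tau}{m^2}\iint\Big|\frac{\delta y}{\delta x+\tau\,\delta y}\Big|^2\om\om'\ge\im\tau\,|G(\tau)|^2 ,
\]
and the middle term is positive. So $G$ has no zeros, and
\[
h(\tau):=\im\frac1{G(\tau)}-\im\tau
\]
is a non-negative harmonic function in the upper half-plane. Such a function dominates the Poisson integral of its values on any horizontal line. In particular,
\[
h(i+i\ep)\ge\frac1\pi\int\frac{h(s+i\ep)}{1+s^2}\,ds .
\]
Fatou's lemma and Lemma~\ref{lem:boundary} give $h(i)\ge m^2/(4\pi Y)$. On the other hand, $-\im G(i)=P_y/(P_x+P_y)$, so
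\[
h(i)\le\frac1{|\im G(i)|}-1=\frac{P_x}{P_y}=\frac1r .
\]
This proves the first inequality in \eqref{eq:ineq}, and with it the theorem.\qed

\subsection{Coercivity below the threshold}

\begin{corollary}\label{cor:coercive}
Let $\alpha>0$, $\beta\ge0$ and $M<M_*$. There is $c_0=c_0(A,M)>0$ such that every $\om$ as in Theorem~\ref{thm:ineq} satisfies
\[
\D\ge c_0\,(Y+m^2).
\]
\end{corollary}
\begin{proof}
By \eqref{eq:Mstar} and \eqref{eq:ineq},
\[
P_y-P_x=\frac{m^2}{4\pi}\,\frac{r-1}{r+1}\le\frac{m^2}{4\pi M_*}\Big(\alpha r+\frac\beta r\Big)\le\frac M{M_*}(\alpha Y+\beta X).
\]
The first inequality is trivial when $r\le1$. Hence $\D\ge(1-M/M_*)\alpha Y$. If $r\ge\frac12$, then $Y\ge m^2/(8\pi M)$. If $r\le\frac12$, then $\D\ge P_x-P_y\ge m^2/(12\pi)$.
\end{proof}

\section{Damping near the Couette flow}\label{sec:couette}

In this section $\om$ is a solution as in Theorem~\ref{thm:couette}, and constants may depend on the data. By the translation symmetry we assume $\bar z(t)=0$; this does not affect the conclusions.

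\subsection{Conservation of energy}
Put $I=X+Y$ and $E=-\frac1{2\pi}\iint\log|\delta z|\,\om\om'$.

\begin{lemma}\label{lem:energy}
The quantity $Y+E$ is constant, $\dot I=2Z$, and $\dot Z=Y+P_x-P_y$. Moreover,
\[
Y(t)\lesssim\log(2+t),\qquad I(t)\lesssim(1+t)^2\log(2+t).
\]
\end{lemma}
\begin{proof}
The formulas for $\dot I$ and $\dot Z$ follow from \eqref{eq:sym}. We may differentiate $E$ along trajectories, since $u$ is bounded and $\iint|\delta z|^{-1}\om\om'$ is bounded uniformly in time. The contribution of $u$ is a multiple of $\int u\cdot u^\perp\om=0$. Therefore
\[
-\dot E=\frac1{2\pi}\iint\frac{\delta x\,\delta y}{|\delta z|^2}\om\om'=2\int yu^y\om=\dot Y .
\]
In particular $|\dot Y|\lesssim1$. As $|\frac d{dt}\sqrt I|\le\sqrt Y$, we first get $I\lesssim(1+t)^3$. Jensen's inequality gives $-E\le\frac{m^2}{4\pi}\log(2I/m)$. This yields the bound on $Y$, and then the bound on $I$.
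\end{proof}

\subsection{An interaction Morawetz estimate}
Let $m_L(t)$ be the largest mass of a vertical strip of width $L/2$ at time $t$.

\begin{proposition}\label{prop:morawetz}
For $L\ge1$ and $T\ge2$,
\begin{equation}\label{eq:morawetz}
\int_0^Tm_L(t)^3\,dt\lesssim L\sqrt{\log T}+\frac TL .
\end{equation}
Consequently,
\begin{equation}\label{eq:Py}
\int_1^\infty P_y(t)\,\frac{dt}t<\infty .
\end{equation}
\end{proposition}
\begin{proof}
Let $\phi$ be the odd function with $\phi'(s)=(1-|s|/L)_+$, and define
\[
\mathcal M(t)=\frac12\iint\delta y\;\phi(\delta x)\,\om\om' .
\]
Then $|\mathcal M|\lesssim L\sqrt Y$, and $\dot{\mathcal M}=\mathcal I_1+\mathcal I_2$ with
\[
\mathcal I_1=\frac12\iint\delta y\,(\delta y+\delta u^x)\,\phi'(\delta x)\,\om\om',\qquad
\mathcal I_2=\frac12\iint\delta u^y\,\phi(\delta x)\,\om\om' .
\]
For $s\in\R$ let $\om^s=\om\one_{\{s\le x\le s+L\}}$ and $w^s=u-u[\om^s]$. We denote by $m^s,\bar y^s,Y^s,P_x^s,P_y^s$ the quantities associated with $\om^s$; windows of zero mass are ignored. For finitely many points $x_k$,
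\begin{equation}\label{eq:windows}
\frac1L\big|\{s:\ x_k\in[s,s+L]\text{ for all }k\}\big|=\phi'(\max_kx_k-\min_kx_k).
\end{equation}

\smallskip\noindent\textbf{Step 1: the term $\mathcal I_1$.}
Use \eqref{eq:windows} with two points, and then \eqref{eq:sym} for $\om^s$. This gives
\[
\mathcal I_1=\frac1L\int m^s\Big(Y^s-P_y^s+\int(y-\bar y^s)(w^s)^x\,\om^s\,dz\Big)ds .
\]

\smallskip\noindent\textbf{Step 2: the term $\mathcal I_2$.}
Since $\phi$ is odd, $\mathcal I_2=\iint u^y(z_1)\phi(x_1-x_3)\,\om_1\om_3$, where $\om_k=\om(z_k)dz_k$. We insert the Biot--Savart law with source point $z_2$ and symmetrize in $z_1,z_2$:
\[
\mathcal I_2=\frac1{4\pi}\iiint\frac{(x_1-x_2)^2}{|z_1-z_2|^2}\;\frac{\phi(x_1-x_3)-\phi(x_2-x_3)}{x_1-x_2}\;\om_1\om_2\om_3 .
\]
The function $\phi'$ is even and non-increasing on $[0,\infty)$. So the difference quotient is at least $\phi'(\max_kx_k-\min_kx_k)$. By \eqref{eq:windows} with three points,
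\[
\mathcal I_2\ge\frac1L\int m^sP_x^s\,ds .
\]

\smallskip\noindent\textbf{Step 3: coercivity in each window.}
Since $0\le\om^s\le M$, Corollary~\ref{cor:coercive} gives $Y^s+P_x^s-P_y^s\ge c_0(Y^s+(m^s)^2)$. The term containing $w^s$ in Step 1 is bounded by $c_0Y^s+C\int|w^s|^2\om^s$. Hence
\[
\dot{\mathcal M}\ge\frac{c_0}L\int(m^s)^3ds-\frac CL\iint|w^s|^2\om^s\,dz\,ds .
\]
The sources of $w^s$ lie outside the window. At a point of the window at distance $d$ from its boundary we therefore have $|w^s|\lesssim\min(1,1/d)$. Integrating in $s$ first shows that the last double integral is bounded independently of $L$ and $t$. Also, a strip of width $L/2$ lies in the window for a set of $s$ of length $L/2$. We conclude that
\[
\dot{\mathcal M}\ge\frac{c_0}2m_L^3-\frac CL .
\]
Integration in time and Lemma~\ref{lem:energy} give \eqref{eq:morawetz}.

Finally, separating the pairs with $|\delta x|\le L/4$ from the others gives $P_y\lesssim m_L+Y/L^2$. With $L=\sqrt T$, H\"older's inequality and \eqref{eq:morawetz} yield $\int_0^TP_y\,dt\lesssim T^{6/7}$. Summing over dyadic intervals proves \eqref{eq:Py}.
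\end{proof}

\subsection{Decay at all large times}
Proposition~\ref{prop:morawetz} controls time averages. To reach every time we use, following~\cite{GL2}, the functional
\begin{equation}\label{eq:F}
\mathcal F(t)=V(t)-\frac1{2\pi}\iint\log\frac{|\delta z|}t\,\om\om',\qquad V(t)=\int\Big(y-\frac xt\Big)^2\om+\frac Y{t^2}.
\end{equation}

\begin{lemma}\label{lem:F}
For $t\ge10$,
\begin{equation}\label{eq:loglog}
V(t)+\int_1^tV(s)\frac{ds}s+\iint\Big|\log\frac{|\delta z|}t\Big|\,\om\om'\lesssim\log\log t .
\end{equation}
\end{lemma}
\begin{proof}
We have $V=Y-2Z/t+I/t^2$, so
\[
\mathcal F=(Y+E)-\frac{2Z}t+\frac I{t^2}+2(P_x+P_y)\log t .
\]
Both $Y+E$ and $P_x+P_y$ are constant. Lemma~\ref{lem:energy} gives the exact identity
\[
\dot{\mathcal F}=-\frac2t(Y+P_x-P_y)+\frac{4Z}{t^2}-\frac{2I}{t^3}+\frac2t(P_x+P_y)=\frac{4P_y-2V}t .
\]
By \eqref{eq:Py}, $\mathcal F(t)+2\int_1^tV\,ds/s\le C$. The only negative contribution to $\mathcal F$ comes from pairs with $|\delta z|>t$. By Jensen's inequality and Lemma~\ref{lem:energy},
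\[
\iint\log_+\frac{|\delta z|}t\,\om\om'\le\frac{m^2}2\log\Big(1+\frac{2I}{mt^2}\Big)\lesssim\log\log t .
\]
This proves \eqref{eq:loglog}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:couette-rate}]
If a disc of radius $\sqrt t$ has mass $\mu$, then \eqref{eq:loglog} gives $\mu^2\log(\sqrt t/2)\lesssim\log\log t$. The bound on $u$ follows from \eqref{eq:local-u} with $\rho=\sqrt t$. By \eqref{eq:loglog} again, $-E=\frac{m^2}{2\pi}\log t+O(\log\log t)$. The formula for the second moment follows because $Y+E$ is constant.
\end{proof}

\subsection{The semicircle law}
In logarithmic time the horizontal positions obey, in the limit, the mean-field equation of a logarithmic gas. We identify the limit through its Stieltjes transform, as is done for Dyson's Brownian motion in~\cite{RS}.

\begin{proof}[Proof of \eqref{eq:semicircle}]
Fix a large $T$ and write $\sigma=\sigma_T$. For $1\le t\le T$ put
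\[
\xi=\frac x{\sigma t},\qquad v=y-\frac xt,\qquad \langle f\rangle=\frac1m\int f\,\om(t)\,dz .
\]
Along trajectories, $\dot\xi=(v+u^x)/(\sigma t)$ and $\dot v=u^y-(v+u^x)/t$. For $g(\xi)=(\zeta-\xi)^{-1}$ with $\im\zeta>0$, we obtain
\begin{equation}\label{eq:test}
\frac d{dt}\Big\langle g(\xi)+\frac v\sigma g'(\xi)\Big\rangle=\frac1\sigma\langle g'(\xi)u^y\rangle+\frac1{\sigma^2t}\big\langle g''(\xi)\,v(v+u^x)\big\rangle .
\end{equation}
Let $t=T^\tau$ with $0\le\tau\le1$, and let $S_T(\tau,\zeta)=\langle g(\xi)\rangle$. We have
\[
\frac{g'(\xi)-g'(\xi')}{\xi-\xi'}=g(\xi)^2g(\xi')+g(\xi)g(\xi')^2 .
\]
Symmetrizing, and using $\sigma^2=\frac m{2\pi}\log T$, we find
\[
\frac1\sigma\langle g'(\xi)u^y\rangle=\frac1{4\pi m\sigma^2t}\iint\frac{(\delta x)^2}{|\delta z|^2}\,\frac{\delta g'}{\delta\xi}\,\om\om'
=-\frac{S_T\,\p_\zeta S_T}{t\log T}+O\Big(\frac{P_y}{\sigma^2t}\Big).
\]
By \eqref{eq:Py}, \eqref{eq:loglog} and the Cauchy--Schwarz inequality,
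\[
\frac1\sigma\sup_{1\le t\le T}V^{1/2}+\frac1{\sigma^2}\int_1^T\big(P_y+V+V^{1/2}\big)\frac{dt}t\to0\qquad\text{as $T\to\infty$}.
\]
Also $S_T(0,\zeta)\to1/\zeta$. Integrating \eqref{eq:test} therefore gives
\[
S_T(\tau,\zeta)=\frac1\zeta-\int_0^\tau S_T\,\p_\zeta S_T\,d\tau'+o(1),
\]
uniformly in $\tau$ and locally uniformly in $\zeta$.

The functions $S_T$ are holomorphic in $\zeta$ and bounded by $1/\im\zeta$. By the Arzel\`a--Ascoli theorem applied to the integral term, every sequence $T\to\infty$ has a subsequence along which they converge locally uniformly. The limit $S$ is $C^1$, holomorphic in $\zeta$, and solves
\[
\p_\tau S+S\p_\zeta S=0,\qquad S(0,\zeta)=1/\zeta .
\]
A characteristic starting in $\{\im\zeta>2\}$ stays in $\{\im\zeta>1\}$ for $\tau\le1$, and $S$ is constant along it. Hence $S(1,\zeta+1/\zeta)=1/\zeta$ for $\im\zeta>2$. By analytic continuation, $S(1,\zeta)=\frac12(\zeta-\sqrt{\zeta^2-4})$, which is the Stieltjes transform of $\frac1{2\pi}\sqrt{4-s^2}\,ds$ on $[-2,2]$.

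The limit does not depend on the subsequence, so the law of $\xi$ at time $T$ converges weakly to this measure. Finally $\langle|y/\sigma-\xi|^2\rangle\le V(T)/(m\sigma^2)\to0$, which gives the joint limit \eqref{eq:semicircle}.
\end{proof}

\section{Damping near hyperbolic flows}\label{sec:hyp}

Now let $\alpha,\beta>0$. Until the proof of Theorem~\ref{thm:threshold}, we assume \eqref{eq:H}, and constants depend only on $A$ and $M$. We use the coordinates
\[
p=\frac{\sqrt\beta\,x+\sqrt\alpha\,y}{\sqrt{\alpha+\beta}},\qquad q=\frac{\sqrt\beta\,x-\sqrt\alpha\,y}{\sqrt{\alpha+\beta}} .
\]
They have unit gradients and satisfy $dp\,dq=\frac{2\lambda}{\alpha+\beta}\,dz$. Along trajectories,
\begin{equation}\label{eq:pq}
\dot p=\lambda p+u\cdot\nabla p,\qquad \dot q=-\lambda q+u\cdot\nabla q .
\end{equation}

\subsection{An isolated vortex cannot stay bounded}

\begin{lemma}\label{lem:nocluster}
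For all $\mu,D>0$ there are $\eta_1,T_1>0$ such that no compact set of particles $F$ with mass at least $\mu$ has the following two properties throughout a time interval of length $T_1$:
\begin{itemize}
\item the diameter of $F(t)$ is at most $D$;
\item the field $w=u-u[\om\one_{F(t)}]$ satisfies $|w(z)-w(z')|\le\eta_1$ for $z,z'\in F(t)$.
\end{itemize}
\end{lemma}
\begin{proof}
Suppose that $F$ has both properties, and let $m\ge\mu$ be its mass.

\smallskip\noindent\textbf{Case 1: $0\le\om\le M<M_*$.}
Constants added to $w$ do not change $dZ/dt$ in Lemma~\ref{lem:virial}. So Corollary~\ref{cor:coercive} gives $\frac d{dt}(Z/m)\ge c_0\mu-D\eta_1$, while $|Z/m|\le D^2$. This is impossible if $\eta_1$ is small and $T_1$ is large.

\smallskip\noindent\textbf{Case 2: $|\om|\le M<M_0$.}
Write $|F|=\pi\rho^2$, so that $\rho^2\ge\mu/(\pi M)$. At a point of a supporting line of $F(t)$, the component of $u[\om\one_{F(t)}]$ normal to that line is at most $M\rho/2$ in absolute value. To see this, choose orthonormal coordinates in which the point is the origin and $F(t)\subset\{x\ge0\}$. The component is bounded by $\frac M{2\pi}\int_{F(t)}|y|\,|z|^{-2}dz$. Among subsets of the half-plane of area $\pi\rho^2$, the integral is largest on a superlevel set of the integrand. That set consists of two half-discs of radius $\rho$ centered at $(0,\pm\rho)$, and the integral over it equals $\pi\rho$.

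Let $W_p$ and $W_q$ be the widths of $F(t)$ in the coordinates $p$ and $q$. They are locally Lipschitz in time. Applying \eqref{eq:pq} at extremal points gives, for almost every $t$,
\[
\frac d{dt}(W_p-W_q)\ge\lambda(W_p+W_q)-2M\rho-2\eta_1 .
\]
Since $W_pW_q\ge\frac{2\lambda}{\alpha+\beta}\pi\rho^2$, the right side is at least $2(M_0-M)\rho-2\eta_1$. As $|W_p-W_q|\le D$, this is again impossible if $\eta_1$ is small and $T_1$ is large.
\end{proof}

\subsection{Halving the thickness}
Fix a closed disc of particles $K$. Put
\[
\om_K=\om\one_{K(t)},\qquad \eta=\sup_{t\ge0}\|u-u[\om_K]\|_{L^\infty}.
\]
Let $\kappa\in(0,\frac12)$ be a small constant, chosen below. We say that $K(t)$ is \emph{$\ell$-thin} if
\begin{enumerate}[(a)]
\item $|\delta q|\le\ell+|\delta p|$ for every pair of points of $K(t)$;
\item every strip $\{c\le p\le c+\ell\}$ has $|\om_K|$-mass at most $\kappa\ell^2$.
\end{enumerate}

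\begin{proposition}\label{prop:halving}
There are $\kappa,\eta_0,T_0>0$ such that the following holds. If $K(t_0)$ is $\ell$-thin and $\eta\le\eta_0\ell$, then $K(t)$ is $\ell$-thin for $t\ge t_0$, and it is $\ell/2$-thin for $t\ge t_0+T_0$.
\end{proposition}
\begin{proof}
By scaling we take $\ell=1$. In this proof masses refer to $|\om_K|$.

\smallskip\noindent\textbf{Step 1: relative velocities.}
Suppose that (b) holds with $2\kappa$ in place of $\kappa$. A disc of radius $\rho\ge1$ then has mass at most $6\kappa\rho$, and a dyadic sum gives
\begin{equation}\label{eq:tail}
\int_{|z'-z|\ge\rho}\frac{|\om_K(z')|}{|z'-z|^2}\,dz'\lesssim\frac\kappa\rho .
\end{equation}
Given two points $z,z'$, let $\rho=1+|\delta z|$. The part of $\om_K$ in $B(z,2\rho)$ induces a velocity $O(\sqrt{\kappa\rho})$. By \eqref{eq:tail}, the rest induces a field with gradient $O(\kappa/\rho)$ on $B(z,\rho)$. Hence $|\delta u|\le C\sqrt\kappa\,(1+|\delta z|)+2\eta$. We fix $\kappa$, and require $\eta_0$ to be small, so that
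\begin{equation}\label{eq:du}
|\delta u|\le\frac\lambda{10}\big(1+|\delta p|+|\delta q|\big).
\end{equation}

\smallskip\noindent\textbf{Step 2: thinness persists.}
Consider two particles of $K$, on an interval starting at $t_0$ on which the assumption of Step 1 holds. By \eqref{eq:pq} and \eqref{eq:du},
\begin{equation}\label{eq:cone}
\frac d{dt}\big(|\delta q|-|\delta p|\big)\le-\frac\lambda5\qquad\text{whenever }|\delta p|+|\delta q|\ge\tfrac12 .
\end{equation}
So (a) persists. Using (a) in \eqref{eq:du}, we then get
\begin{equation}\label{eq:separate}
\frac d{dt}|\delta p|\ge\frac\lambda2|\delta p|\qquad\text{whenever }|\delta p|\ge1 .
\end{equation}
Thus particles of $K$ that lie in a strip of width one also lay in such a strip at all earlier times of the interval. The largest mass of these strips is therefore non-increasing. It is also continuous in time, so it never exceeds $\kappa$. This proves that (a), (b), \eqref{eq:cone} and \eqref{eq:separate} hold for all $t\ge t_0$. By \eqref{eq:cone}, property (a) holds with $\ell=\frac12$ for $t\ge t_0+3/\lambda$.

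\smallskip\noindent\textbf{Step 3: the strips lose mass.}
Let $D$ be the diameter of a parallelogram of widths $2$ in $p$ and $3$ in $q$. Take $\eta_1,T_1$ from Lemma~\ref{lem:nocluster} with $\mu=\kappa/4$. Let $T_2$ and the integer $n$ be large, and put $t_1=t_0+n(T_1+T_2)$. We claim that at time $t_1$ every strip of width one has mass at most $\kappa/4$.

If not, choose a particle of $K$ in a strip of larger mass, and let $p_*(t)$ be its $p$-coordinate. Let $F_s$ be the compact set of particles of $K$ with $|p-p_*|\le1$ at time $s$. By \eqref{eq:separate} these sets decrease with $s$. For $s\in[t_0,t_1]$ their masses lie between $\kappa/4$ and $2\kappa<1$. Hence there is an interval $[s,s']\subset[t_0,t_1]$ of length $T_1+T_2$ such that $F_s\setminus F_{s'}$ has mass at most $1/n$.

Let $F=F_{s'}$ and $t\in[s+T_2,s']$. The set $F(t)$ lies in $\{|p-p_*(t)|\le1\}$, so by (a) its diameter is at most $D$. The field $w$ of Lemma~\ref{lem:nocluster} has three parts.
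\begin{itemize}
\item The particles of $F_s\setminus F$ induce a velocity $O(n^{-1/2})$.
\item The particles of $K\setminus F_s$ satisfy $|p-p_*|\ge e^{\lambda T_2/2}$ by \eqref{eq:separate}. By \eqref{eq:tail}, their field has gradient $O(e^{-\lambda T_2/2})$ on the convex hull of $F(t)$.
\item The particles outside $K$ induce a velocity of size at most $\eta_0$.
\end{itemize}
For large $n,T_2$ and small $\eta_0$, the oscillation of $w$ on $F(t)$ is at most $\eta_1$. This contradicts Lemma~\ref{lem:nocluster} and proves the claim.

By the monotonicity in Step 2, property (b) holds with $\ell=\frac12$ for all $t\ge t_1$. We may take $T_0=n(T_1+T_2)+3/\lambda$.
\end{proof}

\subsection{Conclusion of the proofs of Theorems \ref{thm:hyp} and \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:hyp}]
Let $m=\|\om_{in}\|_{L^1}$. If $K(t)$ is $\ell$-thin, then
\begin{equation}\label{eq:thin-u}
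\|u[\om_K]\|_{L^\infty}\lesssim\ell\log(2+m/\ell^2).
\end{equation}
Indeed, by (b), the disc of radius $\ell$ about a point and each dyadic annulus beyond it contribute $O(\ell)$ to the velocity at that point. The whole region at distance greater than $m/\ell$ contributes $O(\ell)$ as well.

If $K$ has diameter $d$, then $K(0)$ is $\ell$-thin for every $\ell\ge\ell_0:=d\max(1,\sqrt{M/\kappa})$. When $K$ contains the support of $\om_{in}$, we have $\eta=0$ and $m\le Md^2$. Proposition~\ref{prop:halving} shows that $K(t)$ is $2^{-k}\ell_0$-thin for $t\ge kT_0$. Then \eqref{eq:thin-u} gives \eqref{eq:exp}.

For general data, fix $\ell>0$. Choose $K$ so that the mass outside it is small enough to ensure $\eta\le\eta_0\ell$. Start from $2^k\ell\ge\ell_0$ and apply Proposition~\ref{prop:halving} $k$ times. We obtain
\[
\limsup_{t\to\infty}\|u(t)\|_{L^\infty}\lesssim\ell\log(2+m/\ell^2),
\]
and we let $\ell\to0$.
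\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $M\ge M_*$, the steady patch of Lemma~\ref{lem:ellipse} violates (i). If $M<M_*$, then $\alpha>0$ and $\beta\ge0$. For $\beta>0$ we apply Theorem~\ref{thm:hyp}. For $\beta=0$ we rescale time and vorticity so that $\alpha=1$, and apply Theorem~\ref{thm:couette}.
\end{proof}

\subsection{Resolution at the threshold}

\begin{proof}[Proof of Theorem \ref{thm:threshold}]
Constants may now depend on the data. Let $K$ be the support of $\om_{in}$.

\smallskip\noindent\textbf{Step 1: decomposition into clusters.}
Since $u$ is bounded, \eqref{eq:pq} shows that $p_\infty=\lim e^{-\lambda t}p\circ\Phi_t$ exists and is continuous. On $K$ we have
\begin{equation}\label{eq:pinf}
|p\circ\Phi_t-e^{\lambda t}p_\infty|+|q\circ\Phi_t|\le C .
\end{equation}
Let $\nu$ be the image of $\om_{in}\,dz$ under $p_\infty$, and let $c_j$ be its atoms. Put $F_j=K\cap\{p_\infty=c_j\}$ and $\om_j=\om\one_{F_j(t)}$. Let $z_j$ be the point with $(p,q)=(c_j,0)$. Then $F_j(t)$ stays within bounded distance of $e^{\lambda t}z_j$.

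By \eqref{eq:pinf}, the particles of $K$ in any disc of fixed radius at time $t$ have $p_\infty$ in an interval of length $O(e^{-\lambda t})$. The non-atomic part of $\nu$ gives such intervals uniformly small mass. Likewise, $\nu$ gives small mass to small punctured neighborhoods of $c_j$. Hence, by \eqref{eq:local-u},
\begin{equation}\label{eq:decouple}
\Big\|u\Big[\om-\sum_j\om_j\Big]\Big\|_{L^\infty}\to0,\qquad \sup_{F_j(t)}|u-u[\om_j]|\to0\quad\text{for each $j$}.
\end{equation}

Fix $j$. In the next two steps $m,\bar z,X,Y,Z,r,\D$ refer to $\om_j$. Let $\E_j=\{r_*x^2+y^2/r_*\le c\}$ be the critical ellipse of area $m/M_*$, and let
\[
e(t)=\|\om_j(t,\cdot+\bar z)-M_*\one_{\E_j}\|_{L^1}.
\]

\smallskip\noindent\textbf{Step 2: $\D$ controls the distance to the ellipse.}
With $k=m^2/(4\pi M_*)$,
\[
\D=\alpha(Y-kr)+\beta\Big(X-\frac kr\Big)+k\Big(\alpha r+\frac\beta r-M_*\frac{r-1}{r+1}\Big).
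\]
All three terms are non-negative, by Theorem~\ref{thm:ineq} and \eqref{eq:Mstar}. The last vanishes only at $r_*$ and tends to infinity as $r\to0$ or $r\to\infty$. So if $\D\to0$ along a sequence of times, then $r\to r_*$, and $X,Y$ converge to the moments of $M_*\one_{\E_j}$. Consequently
\[
\int\big(r_*x^2+y^2/r_*-c\big)\big(\om_j(t,\cdot+\bar z)-M_*\one_{\E_j}\big)\,dz\to0 .
\]
The integrand is non-negative because $0\le\om_j\le M_*$. Its first factor is bounded away from zero outside any neighborhood of $\p\E_j$. Thus $e\to0$ along the sequence. As the supports are bounded, also $Z\to0$.

\smallskip\noindent\textbf{Step 3: $\D$ tends to zero.}
By Lemma~\ref{lem:virial} and \eqref{eq:decouple}, $\dot Z=\D+o(1)$, and $Z$ is bounded. Fix $T>0$. For all large $t$ there are therefore times $t_-\in[t-1-T,t-1]$ and $t_+\in[t+1,t+1+T]$ with $\D(t_\pm)\le C/T$. Moreover,
\[
\int_{t-1}^{t+1}\D\,ds\le Z(t_+)-Z(t_-)+o(1)\qquad\text{as $t\to\infty$}.
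\]
By Step 2, $Z(t_\pm)$ is arbitrarily small when $T$ is large. Hence $\int_{t-1}^{t+1}\D\to0$. The function $\D$ is Lipschitz in time, since relative velocities in $F_j(t)$ and the integral $\iint|\delta z|^{-1}\om\om'$ are bounded. So $\D(t)\to0$, and then $e(t)\to0$.

\smallskip\noindent\textbf{Conclusion.}
The vector $b=\bar z-e^{\lambda t}z_j$ is bounded and satisfies $\dot b=Ab+o(1)$, by Lemma~\ref{lem:virial} and \eqref{eq:decouple}. Since $A$ is hyperbolic, $b\to0$. Thus $\om_j-M_*\one_{e^{\lambda t}z_j+\E_j}\to0$ in $L^1$ for each $j$. Any finite number of these ellipses are eventually disjoint, and the masses are summable. Hence $\sum_j\om_j-M_*\one_{\E(t)}$ tends to zero in $L^1$. It is bounded by $M_*$, so its velocity tends to zero uniformly. Together with \eqref{eq:decouple}, this proves the theorem.
\end{proof}

\section{Discussion}\label{sec:discuss}

For vorticity of one sign in a linear flow, damping fails at the first amplitude for which a steady vortex exists. Below it there is no coherent state of any kind, whether steady, periodic or irregular.

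The case of both signs is less complete. We do not claim that $M_0$ is optimal for hyperbolic flows, and we do not know the shape of the extremal vortex. For the Couette flow we also leave open the optimal rate in \eqref{eq:couette-rate} and the analogue of Theorem~\ref{thm:threshold}.

Our backgrounds have constant vorticity, so the whole-plane problem of~\cite{GL1} for curved shear profiles is not settled here. Nor have we treated walls, whose image vortices add a term to \eqref{eq:D}. Coherent states near the Couette flow in a channel are studied in~\cite{GLQ}. It would be interesting to know whether the damping threshold for non-negative vorticity in that geometry is again attained by a traveling wave.

\end{document}
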